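# Global solutions of the one-dimensional defocusing NLS with non-decaying data, for every power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $iu_t+u_{xx}=|u|^{p-1}u$ on $\mathbb R$ has a unique global solution for every $p>1$ and every datum in the uniformly local Sobolev space $H^s_{\rm ul}$, $s>1$. No decay, smallness, periodicity or arithmetic condition is imposed. Global existence for general bounded smooth data was previously known only in the integrable case $p=3$. In particular, large quasi-periodic data give global, spatially quasi-periodic solutions.

## 1. Introduction

We study
$$iu_t+u_{xx}=F(u),\qquad u(0)=u_0,\qquad x\in\mathbb R,\tag{1}$$
for either of two classes of nonlinearity:

- **Powers:** $F(z)=|z|^{p-1}z$, with any real $p>1$.
- **Polynomials:** $F(z)=g(|z|^2)z$, where $g$ is a nonconstant real polynomial with positive leading coefficient. Here $p=2\deg g+1$.

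For data such as $\cos x+\cos\sqrt2x$, the mass and energy are infinite. Since (1) has infinite speed of propagation, energy could conceivably arrive from infinity and cause blow-up.

### Previous results

For odd $p$, local existence is known in the modulation space $M^{\infty,1}$ (Bényi–Okoudjou [1]), for classes of almost periodic data (Oh [14]), and for quasi-periodic data (Damanik–Li–Xu [5]). Dodson, Soffer and Spencer [8] stated global existence for bounded smooth data as an open problem, even for $p=3$. They proved it on the lattice and for a regularized nonlinearity.

The cubic case was recently solved using complete integrability. After the small-data theorem of Fillman–Li–Lukić–Zhou [9], Kotani–Wang–Xu–Zhang [13] obtained global solutions for $W^{5,\infty}$ data, for both signs. Klaus [11] proved global well-posedness of the defocusing cubic equation in $M^{\infty,1}$. These proofs rest on the Zakharov–Shabat spectral problem.

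For non-integrable nonlinearities, the global results I know concern special classes of data. Besides periodic data and perturbations of constants, these include certain limit-periodic data (Oh [15]), periodic plus $H^1$ data (Klaus–Kunstmann [12]), and special two-frequency solutions (Wang [18]).

### New results

Let $P_{>N}$ be the smooth projection to frequencies above $N$ (see §2), and let $\|f\|_{2,L}=\sup_{x_0}\|f\|_{L^2(x_0,x_0+L)}$. For $s>1$, let $X^s$ be the space of bounded continuous functions with
$$\|f\|_{X^s}=\|f\|_\infty+\sup_{N=1,2,4,\dots}N^{s-1/2}\|P_{>N}f\|_{2,N}<\infty .$$
If $f\in H^s_{\rm ul}$, then $\|P_{>N}f\|_{2,1}\lesssim N^{-s}$. Hence $H^s_{\rm ul}\subset X^s$, and $C_b^2\subset X^s$ for $s\le2$.

An *$X^s$ solution* is a distributional solution $u\in C(I;C_b(\mathbb R))$ that is bounded in $X^s$ on compact time intervals.

**Theorem 1.** *Let $1<s<\min(p,2)$ and $\|u_0\|_{X^s}\le M$. Then (1) has a unique $X^s$ solution on $\mathbb R$, and*
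$$\|u(t)\|_\infty\le Ce^{C|t|},\qquad C=C(F,s,M).$$
*Two such solutions satisfy*
$$\sup_{|t|\le T}\|u(t)-\tilde u(t)\|_\infty\le C(F,s,M,T)\,\|u_0-\tilde u_0\|_\infty^{1-1/s}.\tag{2}$$

The spaces $X^s$ are nested, so the upper bound on $s$ does not restrict the data. The condition $s>1$ is needed for boundedness even of the free flow: the free evolution of $e^{-ix^2/4}\langle x\rangle^{-1}\in W^{1,\infty}$ is unbounded at $t=1$ (cf. [2]).

**Corollary 2.** *In Theorem 1:*

1. *If $u_0$ is Bohr almost periodic, so is $u(t)$ for every $t$.*
2. *If $u_0(x)=V_0(\omega x)$ with $V_0\in C^2(\mathbb T^\nu)$ and any $\omega\in\mathbb R^\nu$, then $u(t,x)=V(t,\omega x)$ with $V\in C(\mathbb R\times\mathbb T^\nu)$.*
3. *Suppose $F$ is a polynomial. If $u_0\in C_b^\infty$, then $u\in C^\infty(\mathbb R;C_b^\infty)$. If $V_0$ is smooth, or real analytic, then so is $V(t,\cdot)$ for every $t$.*

The new cases are all non-cubic nonlinearities. For $p=3$ we obtain a proof without integrability, although [11] admits rougher data.

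### The method

Part of our argument resembles the bookkeeping that Damanik, Li and Xu [6] use for the derivative NLS. In each Duhamel iteration, they charge the output frequency to the inputs, absorb it in a decay profile, and pay the remaining cost by time integration. Their lifespan depends on the amplitude, because the other inputs are measured in a norm that controls it.

We also charge the output frequency to an input (Lemma 3), with one recursive inequality where they have a sum over trees. The new step is to measure the other inputs by the *energy per unit length* (Proposition 7). A wave of frequency $K$ outruns the energy carried by frequencies much smaller than $K$, so it meets that energy only once. The resulting recursion is sublinear and closes for every $p$. It gives a time step that depends only on the energy per unit length, which is almost conserved at large scales.

Several other tools have known origins:

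- Local energies on long intervals appear in [8], and frequency-truncated energies in [4].
- The interaction functional is of the kind used in [16], in the div-curl form of [17].
- Suprema over translations are used as in [10].
- The recursion in frequency resembles long-time Strichartz estimates [7].
- The uniqueness argument follows an idea of [3].

The proof is self-contained.

## 2. Notation

Put $k=(p-1)/2$. There is a real $C^1$ function $W$ on $\mathbb C$ with
$$W(z)\approx\langle z\rangle^{p+1},\qquad DW(z)h=2\operatorname{Re}(\overline{F(z)}h).$$
We have $|F(z)|\lesssim\langle z\rangle^{2k}|z|$. For integers $j<p$, $F$ is $C^j$ and $|D^jF(z)|\lesssim\langle z\rangle^{p-j}$. If $p\le2$, then $DF$ is globally Hölder of order $p-1$. Set
$$r=p\quad(p\le2),\qquad r=2+\lfloor k/2\rfloor\quad(p>2).$$
Then $r>\max(s,1+k/2)$. Moreover $r\le2$ if $p<5$, $r<p$ if $p>2$, and $r+1<p$ if $p\ge5$.

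The letters $K,L,N,R$ denote powers of $2$, and sums over them are dyadic. Fix a real even $\chi\in C_c^\infty(-2,2)$ equal to $1$ near $[-1,1]$. Put
$$P_{\le N}=\chi(-i\partial_x/N),\qquad P_{>N}=1-P_{\le N},\qquad P_N=P_{\le2N}-P_{\le N}=P_{\le 2N}P_{>N}.$$
These are convolutions with measures of mass $O(1)$. For each integer $n\ge1$, we can also write $P_{>N}f=\partial_x^n(\kappa*f)$ with $\|\kappa\|_1\lesssim N^{-n}$.

For $b\in\{1,2\}$ and a time interval $I=[0,T]$, write
$$\|f\|_{b,L}=\sup_{x_0}\|f\|_{L^b(x_0,x_0+L)},\qquad [f]_{b,L}=\sup_{x_0}\|f\|_{L^b(I\times(x_0,x_0+L))}.$$
These norms are translation invariant, so convolution in $x$ with a finite measure is bounded on them. Replacing $L$ by $L'\ge L$ multiplies them by a factor between $1$ and $(L'/L)^{1/b}$.

A *weight of scale $L$* is a function $\rho(x)=e^{-|x-x_0|/L}$. It satisfies $|\rho'|\le\rho/L$ and $\sup_{x_0}\int\rho|f|\approx\|f\|_{1,L}$, and likewise in space-time.

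If $f$ is bounded with spectrum in $[-4N,4N]$, $N\ge1$, then Bernstein's inequality gives $\|f\|_\infty\lesssim N^{1/2}\|f\|_{2,1}$. Summing over dyadic pieces,
$$\|P_{>N}f\|_\infty\lesssim N^{1-s}\|f\|_{X^s}.\tag{3}$$

## 3. Charging the output frequency to one input

In this section $u$ is any bounded continuous function on $I\times\mathbb R$. The letter $\mu$ denotes a time-independent probability measure on $\mathbb R$. An *envelope* is a function of the form
$$U=\big(\mu*\langle u\rangle^{p+1}\big)^{1/(p+1)}.$$
Both $\mu$ and $U$ may change from line to line. Translates of envelopes are envelopes. Jensen's inequality and averaging of measures give
$$|\kappa*u|\le\|\kappa\|_1U,\qquad \mu*U_1^a\le U^a\quad(0\le a\le p+1),\qquad U_1+U_2\lesssim U.$$

Define the translation-invariant norm
$$\|w\|_{Y_L}=\sup_U\,[U^kw]_{2,L}.$$
Fix a base frequency $N_0\ge1$. Put $h_{N_0}=u$ and $h_K=P_{>K}u$ for $K>N_0$, and let
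$$S_L(N)=\sum_{N_0\le K\le N}(K/N)^r\|h_K\|_{Y_L}.$$

For $0\le a\le2k$, say that $f$ has *type $(a,N)$* if
$$|f|\lesssim\sum_{N_0\le K\le N}(K/N)^r\,\mu_K*\big(U_K^a\cdot(\mu_K'*|h_K|)\big).$$
Type is preserved by sums of boundedly many terms and by convolution with measures of mass $O(1)$. By Cauchy–Schwarz and translation invariance, any $f$ of type $(a,N)$ satisfies
$$[U^{2k-a}fw]_{1,L}\lesssim S_L(N)\|w\|_{Y_L}.\tag{4}$$

**Lemma 3.** *Let $N\ge N_0$. Then $P_{>N}F(u)$ and $F(u)-F(P_{\le N}u)$ have type $(2k,N)$. If $p\ge5$, then $P_{>N}DF(u)$ has type $(2k-1,N)$. The constants depend only on $F$.*

*Proof.* Let $(\Psi,a)$ be $(F,2k)$ or $(DF,2k-1)$. Write $v_K=P_{\le K}u$ and $v=v_N$. Since $|\Psi(u)-\Psi(v)|\lesssim U^a|P_{>N}u|$, it remains to treat $P_{>N}\Psi(v)$. We use
$$|\partial_x^nv_K|\lesssim K^nU,\qquad|\partial_x^n(v_{2K}-v_K)|\lesssim K^n\mu*|h_K|,\qquad|\partial_x^nv_{N_0}|\lesssim N_0^n\mu*|h_{N_0}|.\tag{5}$$

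Suppose $p>2$. Then $r$ is an integer, $r\le a+1$, and $|P_{>N}\Psi(v)|\lesssim N^{-r}\mu*|\partial_x^r\Psi(v)|$. By the chain rule, $|\partial_x^r\Psi(v)|$ is bounded by finitely many terms $C\langle v\rangle^{a+1-j}\pi(v)$, where
$$\pi(v)=\prod_{i=1}^j|\partial_x^{n_i}v|,\qquad n_i\ge1,\quad\sum n_i=r.$$
Write $\pi(v)=\pi(v_{N_0})+\sum_{N_0\le K<N}(\pi(v_{2K})-\pi(v_K))$. Then (5) gives
$$\pi(v)\lesssim\sum_{N_0\le K\le N}K^rU_K^{j-1}\,(\mu_K'*|h_K|).\tag{6}$$
Multiplying by $\langle v\rangle^{a+1-j}\lesssim U^{a+1-j}$ proves the claim.

Suppose $p\le2$. Insert
$$F(v(x-y))-F(v(x))=DF(v(x))\big(v(x-y)-v(x)\big)+O\Big(|y|^p\!\int_0^1|v_x(x-\theta y)|^p\,d\theta\Big)$$
into the convolution defining $P_{\le N}$. This gives
$$|P_{>N}F(v)|\lesssim\langle v\rangle^{p-1}|P_{>N}v|+N^{-p}\mu*|v_x|^p.$$
The first term has the required type. For the second, the same telescoping proves (6) for $\pi(v)=|v_x|^p$, with $j=r=p$. ∎

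## 4. Local theory

If $iw_t+w_{xx}=f$, then
$$\partial_t|w|^2+\partial_xJ=2\operatorname{Im}(\bar wf),\qquad J=2\operatorname{Im}(\bar ww_x).\tag{7}$$
Suppose $w\in C^1([0,T];C_b)$ has spectrum in $[-4K,4K]$. Then $\|J\|_{1,L}\lesssim K\|w\|_{2,L}^2$. Integrating (7) against weights of scale $K$ and applying Gronwall's inequality gives, with an absolute constant $C$,
$$\|w(T)\|_{2,K}^2\le Ce^{CT}\big(\|w(0)\|_{2,K}^2+[\bar wf]_{1,K}\big).\tag{8}$$

**Lemma 4.** *For $|t|\le1$,*
$$\|e^{it\partial_x^2}f\|_{X^s}\lesssim\|f\|_{X^s},\qquad\|F(f)\|_{X^s}\lesssim\|\langle f\rangle\|_\infty^{2k}\|f\|_{X^s}.$$

*Proof.* By (8), $\|e^{it\partial_x^2}P_Kf\|_{2,K}\lesssim K^{1/2-s}\|f\|_{X^s}$. Sum over $K\ge N$, and use Bernstein's inequality for the supremum norm. The operator $e^{it\partial_x^2}P_{\le1}$ has a kernel bounded in $L^1$. This proves the first estimate, for every $s>1$.

For the second, Lemma 3 with $N_0=1$ gives
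$$\|P_{>N}F(f)\|_{2,N}\lesssim\|\langle f\rangle\|_\infty^{2k}\|f\|_{X^s}\sum_{1\le K\le N}(K/N)^r(N/K)^{1/2}K^{1/2-s}.$$
The sum is $O(N^{1/2-s})$ because $s<r$. ∎

**Proposition 5.** *Each $u_0\in X^s$ has a unique maximal forward $X^s$ solution. If its lifespan is finite, then $\|u(t)\|_\infty$ is unbounded. Any two solutions bounded by $M$ in $X^s$ on $[0,T]$ satisfy (2) on that interval.*

*Proof.* Consider $iu^N_t+u^N_{xx}=P_{\le N}F(u^N)$ with datum $P_{\le N}u_0$. This is a locally Lipschitz ODE in the space of bounded functions with spectrum in $[-2N,2N]$. By Duhamel's formula and Lemma 4, $u=u^N$ satisfies
$$\|u(t)\|_{X^s}\le C\|u_0\|_{X^s}+C\int_0^t\|\langle u\rangle\|_\infty^{2k}\|u\|_{X^s}\,dt',\qquad0\le t\le1.\tag{9}$$
So the $u^N$ are uniformly bounded in $X^s$ for a time depending only on a bound for $\|u_0\|_{X^s}$.

For fixed $K$, the first derivatives of $P_{\le K}u^N$ in $t$ and $x$ are bounded uniformly in $N$. Together with (3), this makes the family uniformly equicontinuous. A locally uniform subsequential limit is an $X^s$ solution.

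Every $X^s$ solution satisfies (9): apply Duhamel's formula to $P_{\le N}u$ and let $N\to\infty$. By Gronwall's inequality, a bound in $L^\infty$ gives a bound in $X^s$, and hence continuation.

Finally, take two solutions and put $\eta=\|u_0-\tilde u_0\|_\infty$ and $w=P_{\le N}(u-\tilde u)$. Then $\|F(u)-F(\tilde u)\|_{2,N}\lesssim\|w\|_{2,N}+N^{1/2-s}$. By (8) and Gronwall's inequality, $\|w(t)\|_{2,N}\lesssim N^{1/2}\eta+N^{1/2-s}$. Bernstein's inequality and (3) give
$$\|u(t)-\tilde u(t)\|_\infty\lesssim N\eta+N^{1-s}.$$
Optimizing in $N$ proves (2) and uniqueness. ∎

## 5. A local energy law

Define
$$e_N=|\partial_xP_{\le N}u|^2+W(P_{\le N}u),\qquad d_N=e_N+\langle u\rangle^{p+1}.$$
The next lemma says that $e_N$ travels at speed $O(N)$, up to a source that is quadratic in the high frequencies.

**Lemma 6.** *Let $u$ be an $X^s$ solution on $I$ with $\langle u\rangle^k\le N_0$, and let $N\ge16N_0$. Then $\partial_te_N+\partial_xj_N=q_N$, where*
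$$|j_N|\lesssim N\,\mu*d_N,\qquad[q_N]_{1,L}\lesssim N^2S_L(N)^2\quad\text{for all }L.$$
*The constants depend only on $F$.*

*Proof.* Let $v=P_{\le N}u$ and
$$G=P_{\le N}F(u)-F(v)=F(u)-F(v)-P_{>N}F(u).$$
By Lemma 3, $G$ has type $(2k,N)$. Since $iv_t+v_{xx}=F(v)+G$,
$$\partial_te_N=2\partial_x\operatorname{Re}(\bar v_xv_t)-2\operatorname{Re}(\bar Gv_t).$$
We have $|v_t|\lesssim N\mu*|v_x|+U^p$ and $U^p\le NU^{k+1}$. Hence $|v_xv_t|\lesssim N\mu*d_N$, and the first term goes into the flux. It remains to treat $\bar Gv_t$.

*Case $p<5$.* Here $r\le2$. Since $|F(u)|\lesssim N_0^2|u|$,
$$\|v_t\|_{Y_L}\lesssim\sum_{N_0\le K\le N}K^2\|h_K\|_{Y_L}\le N^2S_L(N).$$
By (4), we may take $q_N=-2\operatorname{Re}(\bar Gv_t)$.

*Case $p\ge5$.* Put $\ell=P_{\le N/16}v_t$, so that $|\ell|\lesssim N^2U$. Split
$$\bar Gv_t=\bar G\,(v_t-\ell)+(P_{>N/4}\bar G)\,\ell+(P_{\le N/4}\bar G)\,\ell.$$

For the first term, write
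$$v_t-\ell=iP_{\le N}\big(\partial_x^2P_{>N/16}u-P_{>N/16}F(u)\big).$$
Lemma 3 and $U^{2k}\le N_0^2$ give $\|v_t-\ell\|_{Y_L}\lesssim N^2S_L(N)$. By (4), this term goes into $q_N$.

The second term is $O(N^2U^{p+1})$ and has spectrum in $|\xi|\ge N/8$. It is therefore fixed by $P_{>N/16}$. So it is the $x$-derivative of a function bounded by $CN\mu*\langle u\rangle^{p+1}$, and it goes into the flux.

For the third term, put $h=P_{>N}u$. We have $P_{\le N/4}G=P_{\le N/4}(F(u)-F(v))$ and
$$F(u)-F(v)=DF(u)h+O(U^{2k-1}|h|^2).$$
The product $(P_{\le N/4}DF(u))h$ has spectrum in $|\xi|\ge N/2$, so $P_{\le N/4}$ annihilates it. Thus
$$|P_{\le N/4}G|\lesssim\mu*(f|h|),\qquad f=|P_{>N/4}DF(u)|+U^{2k-1}|h|.$$
By Lemma 3, $f$ has type $(2k-1,N)$. Using $|\ell|\lesssim N^2U$ and (4), the third term has $[\,\cdot\,]_{1,L}$ norm at most $CN^2S_L(N)\|h\|_{Y_L}\le CN^2S_L(N)^2$. It goes into $q_N$. ∎

## 6. The main estimate

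Fix $0<\sigma<s-1$. Define the energy per unit length at scale $L$, and the size of the tail above frequency $R$, by
$$\mathcal E_L(t)=\frac1L\sup_{x_0}\int e^{-|x-x_0|/L}e_L(t,x)\,dx,\qquad A_R(t)=\sup_{K\ge R}K^{1/2}\Big(\frac KR\Big)^{\sigma}\|P_{>K}u(t)\|_{2,K}.$$
Both are continuous in $t$ for an $X^s$ solution. For $A_R$, this holds because each term is continuous and the terms tend to zero as $K\to\infty$, locally uniformly in $t$.

Throughout this section, $u$ is an $X^s$ solution on $I=[0,T]$ with $T\le1$, and
$$\mathcal E_R(t)\le B,\qquad A_R(t)\le B\qquad(t\in I).\tag{H}$$
**Implicit constants may depend on $F,\sigma,B$, but not on $R$, $T$ or $u$.**

### Fixed-time bounds

Summing dyadic pieces, the bound on $A_R$ gives, for $R\le N\le L$,
$$\|P_{>N}u\|_\infty\lesssim(R/N)^\sigma,\qquad\|\partial_x(P_{\le L}-P_{\le N})u\|_{2,L}\lesssim L^{1/2}(R/N)^\sigma.\tag{10}$$
In particular $\langle u\rangle\lesssim\langle P_{\le R}u\rangle$. Combining (10) with the bound on $\mathcal E_R$,
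$$\|d_N\|_{1,L}\lesssim L\qquad\text{whenever }L\ge\max(N,R).\tag{11}$$
For $K<R$ we have $P_{>K}=P_{>K}P_{\le R}+P_{>R}$. With Bernstein's inequality, this gives
$$\|P_{>K}u\|_{2,R}\lesssim R^{1/2}/K,\qquad\|P_{>K}u\|_\infty\lesssim(R/K)^{1/2}\qquad(1\le K\le R).\tag{12}$$
For $v=P_{\le R}u$, the fundamental theorem of calculus gives
$$\|v\|_\infty^{k+2}\lesssim R^{-1}\big\||v|^{k+2}\big\|_{1,R}+\big\||v|^{k+1}\big\|_{2,R}\|v_x\|_{2,R}\lesssim R.$$
Hence
$$\|\langle u\rangle\|_\infty\lesssim R^{1/(k+2)}.\tag{13}$$

We may therefore choose $N_0\approx R^{k/(k+2)}$ with $\langle u\rangle^k\le N_0$. From now on assume $R\ge R_*(F,\sigma,B)$, with $R_*$ so large that $16N_0\le R$.

### The space-time bound

Put $L_K=\max(K,R)$ and define the decay profile
$$m(K)=\begin{cases}K^{-1}(R/K)^{k/2},&K\le R,\\K^{-1}(R/K)^{\sigma},&K\ge R.\end{cases}$$
Note that $m(N_0)\approx1$. Let
$$\beta=\sup_{K\ge N_0}\frac{\|h_K\|_{Y_{L_K}}}{L_K^{1/2}m(K)}.$$
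This is finite by (H), since $U^k\le N_0$. Because $r>1+\max(k/2,\sigma)$,
$$S_L(K)\lesssim\beta L^{1/2}m(K)\qquad(K\ge N_0,\ L\ge L_K).\tag{14}$$

**Proposition 7.** $\beta^2\lesssim T^{1/(k+1)}$.

*Proof.* Let $\Theta=T^{1/(k+1)}(1+\beta^2)^{k/(k+1)}$. By (11),
$$\|u\|_{Y_L}^2\lesssim TL\le\Theta L\qquad(L\ge R).\tag{15}$$
We will prove that
$$\|P_Ku\|_{Y_{L_K}}^2\lesssim\Theta\,L_Km(K)^2\qquad(K\ge N_0).\tag{16}$$
The sequence $L_K^{1/2}m(K)$ decreases geometrically. Summing (16), and using (15) for $h_{N_0}$, therefore gives
$$\beta^2\lesssim T^{1/(k+1)}(1+\beta^2)^{k/(k+1)}.$$
Since $\beta<\infty$ and $k/(k+1)<1$, this implies first $\beta\lesssim1$ and then the proposition.

To prove (16), let $\delta\le1/2$ be a small dyadic constant depending only on $F$, to be fixed in Step 3. Put
$$N=\delta K,\qquad L=L_K,\qquad\lambda=L/K\ge1,\qquad\alpha=L\lambda^{-k}m(K)^2.$$
If $N<16N_0$, then $m(K)\approx1$ and (16) follows from (15). So assume $N\ge16N_0$. By (H), (10), (12) and (14),
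$$\|P_{>K}u\|_{2,L}^2\lesssim\alpha,\qquad\|P_{>N}u\|_\infty^2\lesssim_\delta\lambda,\qquad S_L(K)^2\lesssim\beta^2\lambda^k\alpha,\qquad K^2\alpha\le L.\tag{17}$$

*Step 1: narrow frequency bands.* Choose $\psi\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\psi(\xi-n)=1$. Then $P_Ku$ is a sum of $O(1/\delta)$ pieces
$$w=\Pi u,\qquad\Pi=\psi\big((-i\partial_x-\xi_0)/N\big)P_K,\qquad\xi_0\in N\mathbb Z,\quad|\xi_0|\ge K/2.$$
Each $\Pi$ is $P_{>K}$ followed by convolution with a kernel of $L^1$ norm $O(1)$. Also $w_x=i\xi_0w+\kappa*w$, where $\|\kappa\|_1\le CN$ with $C$ absolute. So the current in (7) is
$$J=2\xi_0|w|^2+2\operatorname{Im}\big(\bar w\,(\kappa*w)\big).\tag{18}$$
Define
$$Z(w)^2=\sup_{\rho,\,y}\int_I\!\int\rho(x)^2\,d_N(t,x+y)\,|w(t,x)|^2\,dx\,dt,$$
where $\rho$ ranges over weights of scale $L$ and $y\in\mathbb R$. This quantity is finite. As a function of $w$, $Z$ is a translation-invariant norm, so $Z(\kappa*w)\le CNZ(w)$.

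*Step 2: the interaction identity.* Fix $\rho$ and $y$. Let $e,j,q$ be the translates by $y$ of $e_N,j_N,q_N$. By Lemma 6 and (7),
$$\partial_t(\rho e)+\partial_x(\rho j)=f_1:=\rho q+\rho'j,$$
$$\partial_t(\rho|w|^2)+\partial_x(\rho J)=f_2:=2\rho\operatorname{Im}(\bar w\,\Pi F(u))+\rho'J.$$
By (11) and (17), at each time
$$\|\rho e\|_{L^1}\lesssim L,\qquad\|\rho|w|^2\|_{L^1}\lesssim\alpha.$$
By Lemma 6, (11) and (17),
$$\|f_1\|_{L^1(I\times\mathbb R)}\lesssim_\delta K^2S_L(K)^2+N\lesssim(1+\beta^2)\lambda^kL.$$
The function $\Pi F(u)$ has type $(2k,K)$, and $\|w\|_{Y_L}\lesssim S_L(K)$. So (4) and (17) give
$$\|f_2\|_{L^1(I\times\mathbb R)}\lesssim S_L(K)^2+(K/L)\alpha\lesssim(1+\beta^2)\lambda^k\alpha.$$

Now let
$$\mathcal I(t)=\iint_{z<x}(\rho e)(t,z)\,(\rho|w|^2)(t,x)\,dz\,dx.$$
Then $0\le\mathcal I\lesssim L\alpha$, and
$$\mathcal I'=\int\rho^2\big(eJ-j|w|^2\big)\,dx+\iint_{z<x}\Big(f_1(z)\,(\rho|w|^2)(x)+(\rho e)(z)\,f_2(x)\Big)\,dz\,dx.$$
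Integrating in time,
$$\Big|\int_I\!\int\rho^2\big(eJ-j|w|^2\big)\Big|\lesssim_\delta(1+\beta^2)\lambda^kL\alpha.\tag{19}$$

*Step 3: absorption.* Insert (18) into (19). Since $e_N\le d_N$ and $|j_N|\lesssim N\mu*d_N$, the terms containing $\kappa*w$ and $j$ are at most $C_FNZ(w)^2$. Here $C_F$ depends only on $F$. Dividing by $2|\xi_0|\ge K$ gives
$$\int_I\!\int\rho^2e|w|^2\le C_F\delta Z(w)^2+C_\delta(1+\beta^2)\lambda^{k+1}\alpha.$$
Moreover $d_N\le C_F(e_N+|P_{>N}u|^{2k+2})$, and $|P_{>N}u|^{2k+2}\lesssim_\delta\lambda^{k+1}$ by (17). Taking the supremum over $\rho$ and $y$,
$$Z(w)^2\le C_F^2\delta Z(w)^2+C_\delta(1+\beta^2)\lambda^{k+1}\alpha.$$
Fix $\delta$ with $C_F^2\delta\le1/2$. Then $Z(w)^2\lesssim(1+\beta^2)\lambda^{k+1}\alpha$.

*Step 4: interpolation.* Every envelope satisfies $U^{2k+2}\le\mu*d_N$. By Hölder's inequality,
$$\|w\|_{Y_L}^2\lesssim\big([w]_{2,L}^2\big)^{\frac1{k+1}}\big(Z(w)^2\big)^{\frac k{k+1}}\lesssim(T\alpha)^{\frac1{k+1}}\big((1+\beta^2)\lambda^{k+1}\alpha\big)^{\frac k{k+1}}=\Theta\lambda^k\alpha.$$
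Since $\lambda^k\alpha=Lm(K)^2$, summing over the $O(1/\delta)$ pieces proves (16). ∎

### Propagation of the hypotheses

**Proposition 8.** *Assume (H) with $R\ge R_*$. There are constants $C_*=C_*(\sigma)$ and $C_1=C_1(F,\sigma,B)$ such that, for $t\in I$,*
$$A_R(t)\le C_*A_R(0)+C_1T^{1/(2k+2)},\tag{20}$$
$$\mathcal E_R(t)\le\mathcal E_R(0)+C_1T^{1/(k+1)},\tag{21}$$
$$\mathcal E_L(t)\le\mathcal E_L(0)+C_1(R/L)^{\sigma/2}\qquad(L\ge R).\tag{22}$$

*Proof.* For $K\ge R$, apply (8) to $w=P_Ku$. By Lemma 3, (4) and (14),
$$[\bar w\,P_KF(u)]_{1,K}\lesssim S_K(K)^2\lesssim\beta^2K^{-1}(R/K)^{2\sigma}.$$
The constant in (8) is absolute. Taking square roots, summing the dyadic pieces and using Proposition 7 gives (20).

Let $R\le N\le L$, and let $\rho$ be a weight of scale $L$. By Lemma 6, (11), (14) and Proposition 7,
$$\frac1L\Big|\int\rho\,\big(e_N(t)-e_N(0)\big)\,dx\Big|\lesssim T\frac NL+T^{1/(k+1)}\Big(\frac RN\Big)^{2\sigma}.$$
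Taking $N=L=R$ gives (21).

By (10) and (11), $L^{-1}\|e_L-e_N\|_{1,L}\lesssim(R/N)^\sigma$ at each time. Taking $N\approx\sqrt{RL}$ and recalling that $\sigma<1$ gives (22). ∎

## 7. Proof of Theorem 1

By the symmetry $u(t)\mapsto\overline{u(-t)}$, it suffices to consider $t\ge0$. Let $u$ be the maximal solution, defined on $[0,T^*)$.

For every $L\ge1$,
$$\|\partial_xP_{\le L}u_0\|_{2,L}\lesssim L^{1/2}M\Big(1+\sum_{K\ge1}K^{1-s}\Big).$$
So there is $\Lambda=\Lambda(F,s,M)\ge1$ with $\mathcal E_L(0)\le\Lambda-1$ for all $L\ge1$. Also $A_R(0)\le R^{-\sigma}M$.

Choose the constants in the following order:

1. Put $B=\Lambda+C_*+2$. This determines $R_*$ and $C_1$.
2. Choose $\tau\in(0,1]$ with $C_1\tau^{1/(2k+2)}\le1$.
3. Choose a dyadic $Q$ with $Q^{-\sigma}B\le1$ and $C_1\sum_{i\ge1}Q^{-i\sigma/2}\le1$.
4. Choose $R_0\ge R_*$ with $R_0^{-\sigma}M\le1$, and put $R_n=Q^nR_0$.

We claim that, whenever $n\tau<T^*$,
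$$A_{R_n}(n\tau)\le1,\qquad\mathcal E_L(n\tau)\le\Lambda-1+C_1\sum_{i=0}^{n-1}(R_i/L)^{\sigma/2}\quad(L\ge R_n).\tag{23}$$
This holds for $n=0$. Assume it for $n$. By the choice of $Q$, we have $\mathcal E_{R_n}(n\tau)\le\Lambda$.

Consider the interval $I_n=[n\tau,(n+1)\tau]\cap[0,T^*)$. On any initial segment of $I_n$ where (H) holds with $R=R_n$, estimates (20) and (21) improve it to
$$A_{R_n}\le C_*+1<B,\qquad\mathcal E_{R_n}\le\Lambda+1<B.$$
By continuity, (H) holds on all of $I_n$. If $(n+1)\tau<T^*$, then (22) and the inequality $A_{QR}\le Q^{-\sigma}A_R$ give (23) for $n+1$. This proves the claim.

By (13),
$$\|u(t)\|_\infty\lesssim(Q^nR_0)^{1/(k+2)}\qquad(t\in I_n).$$
The step $\tau$ does not depend on $n$. Hence $\|u(t)\|_\infty\le Ce^{Ct}$ on $[0,T^*)$, and Proposition 5 gives $T^*=\infty$.

By (9), the $X^s$ norm of $u$ on $[0,T]$ is bounded in terms of $F,s,M,T$. Proposition 5 then gives (2). ∎

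## 8. Proof of Corollary 2

Let $\Phi_t:X^s\to X^s$ be the solution map. By uniqueness, it commutes with translations.

**Part 1.** Apply (2) to $u_0$ and its translates. Every $\varepsilon$-almost period of $u_0$ is then a $C\varepsilon^{1-1/s}$-almost period of $u(t)$.

**Part 2.** The map $\theta\mapsto f_\theta=V_0(\theta+\omega\,\cdot)$ is continuous from $\mathbb T^\nu$ into $C_b^2\subset X^s$. Set
$$V(t,\theta)=(\Phi_tf_\theta)(0).$$
This function is continuous by (2). Translation invariance gives $u(t,x)=V(t,\omega x)$.

**Part 3.** The operator $P_{>N}$ annihilates $(P_{\le N/4}f_1)(P_{\le N/4}f_2)$. Hence, for every $\gamma>1$,
$$\|f_1f_2\|_{X^\gamma}\lesssim\|f_1\|_\infty\|f_2\|_{X^\gamma}+\|f_2\|_\infty\|f_1\|_{X^\gamma}.$$
For polynomial $F$, Lemma 4 and Proposition 5 therefore hold in every $X^\gamma$. Since $\|u(t)\|_\infty$ is locally bounded, $X^\gamma$ regularity persists for all time. By (3), $\bigcap_\gamma X^\gamma=C_b^\infty$. Smoothness in time follows from the equation.

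The product estimate also shows that the Duhamel map is a bounded real-polynomial map of $(u_0,u)$. Here $u_0\in X^s$, and $u$ lies in the Banach space of functions in $C([0,T];C_b)$ that are bounded in $X^s$. For small $T$, depending only on a bound for $\|u_0\|_{X^s}$, this map is a contraction in $u$ on a ball. By the analytic implicit function theorem, its fixed point depends real analytically on $u_0$.

Composing finitely many such steps, which Theorem 1 permits, shows that $\Phi_t$ is real analytic on $X^s$ for every $t$. If $V_0$ is smooth or real analytic, then so is $\theta\mapsto f_\theta\in X^s$, and hence so is $V(t,\cdot)$. ∎

In particular, for polynomial $F$, quasi-periodic data with exponentially decaying Fourier coefficients, the class considered in [6], keep exponential decay for all time, at a rate that may depend on $t$.

## References

1. Á. Bényi, K. Okoudjou, *Local well-posedness of nonlinear dispersive equations on modulation spaces*, Bull. Lond. Math. Soc. 41 (2009).
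2. J. Bona, J.-C. Saut, *Dispersive blow-up II. Schrödinger-type equations, optical and oceanic rogue waves*, Chin. Ann. Math. Ser. B 31 (2010).
3. J. Bourgain, *Invariant measures for NLS in infinite volume*, Comm. Math. Phys. 210 (2000).
4. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Almost conservation laws and global rough solutions to a nonlinear Schrödinger equation*, Math. Res. Lett. 9 (2002).
5. D. Damanik, Y. Li, F. Xu, *Existence, uniqueness and asymptotic dynamics of nonlinear Schrödinger equations with quasi-periodic initial data: I. The standard NLS*, arXiv:2405.19583.
6. D. Damanik, Y. Li, F. Xu, *Existence, uniqueness and asymptotic dynamics of nonlinear Schrödinger equations with quasi-periodic initial data: II. The derivative NLS*, arXiv preprint (2024).
7. B. Dodson, *Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schrödinger equation when $d\ge3$*, J. Amer. Math. Soc. 25 (2012).
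8. B. Dodson, A. Soffer, T. Spencer, *The nonlinear Schrödinger equation on $\mathbb Z$ and $\mathbb R$ with bounded initial data: examples and conjectures*, J. Stat. Phys. 180 (2020); arXiv:2003.08849.
9. J. Fillman, L. Li, M. Lukić, Q. Zhou, *Almost periodic solutions of the cubic defocusing nonlinear Schrödinger equation*, arXiv:2508.01132.
10. M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations*, arXiv:2410.10052.
11. F. Klaus, *Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\mathbb R)$*, arXiv:2609.29147.
12. F. Klaus, P. Kunstmann, *Global wellposedness of NLS in $H^1(\mathbb R)+H^s(\mathbb T)$*, arXiv:2109.11341.
13. S. Kotani, Y. Wang, J. Xu, S. Zhang, *Global flows for the cubic nonlinear Schrödinger equation without decay assumptions*, arXiv:2609.23324.
14. T. Oh, *On nonlinear Schrödinger equations with almost periodic initial data*, arXiv:1405.7330.
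15. T. Oh, *Global existence for the defocusing nonlinear Schrödinger equations with limit periodic initial data*, arXiv:1502.02258.
16. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
17. L. Tu, Y. Zhou, *Physical space proof of bilinear estimates and applications to nonlinear dispersive equations*, arXiv:2410.13656.
18. W.-M. Wang, *Infinite energy quasi-periodic solutions to nonlinear Schrödinger equations on $\mathbb R$*, arXiv:1908.11627.
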